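\documentclass[12pt,reqno]{amsart}
\usepackage{a4,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\HH{{\mathbb H}}
\def\DD{{\mathbb D}}
\def\cc{{\mathsf c}}

\begin{document}

\title[Envelopes in coverings of K\"ahler surfaces]{Pseudoconvex envelopes in the universal covering of a compact K\"ahler surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the universal covering of a compact K\"ahler surface. We show that every compact subset of $X$ lies in a relatively compact, locally Stein domain. If $X$ contains no compact curves, these domains are Stein, so $X$ is an increasing union of Stein manifolds. This is a weak form of the Shafarevich conjecture in dimension two, and it requires no hypothesis on the fundamental group. The same holds for every Galois covering with non-amenable group. In particular it applies to the quotients of the ball and of the bidisc by normal, non-coamenable subgroups of torsion-free cocompact lattices.

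The main ingredient is an $L^2$-estimate for the Levi form of the equilibrium potential of a pseudoconcave set. In the non-amenable case it turns an unbounded envelope into an invariant family of positive pluriharmonic functions.
\end{abstract}

\maketitle

\section{Introduction}

By a classical theorem of Siegel, a bounded domain in $\C^n$ which covers a compact manifold is a domain of holomorphy. The Shafarevich conjecture asks for a similar property of the universal covering $X$ of any projective, or compact K\"ahler, manifold $M$, namely that $X$ be holomorphically convex. When $X$ contains no compact subvarieties of positive dimension, $M$ is said to have \emph{large fundamental group}, and the conjecture predicts that $X$ is Stein (cf.\,\cite{Kol95}).

The conjecture holds for elliptic surfaces \cite{GuSh85}, and for manifolds with linear fundamental group (\cite{Kat97}, \cite{KaRa98}, \cite{Eys04}, \cite{EKPR12}, \cite{CCE15}). Further cases are treated in \cite{Nap90}. These results start from a fibration of $M$ or from a linear representation of $\pi_1(M)$. On the other hand, a counterexample in dimension four, with large fundamental group, was recently announced in \cite{OAI26}.

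We approach the question through envelopes. In \cite{GeIa22}, Geatti and Iannuzzi describe the smallest Stein domain containing a given domain in a Hermitian symmetric space, assuming invariance under a maximal unipotent group. Their method rests on the Levi form of invariant functions. In this paper the group is discrete and cocompact, and we ask whether the smallest pseudoconvex domain containing a compact set stays bounded. This is necessary for holomorphic convexity. In dimension two it is always true.

\medskip\noindent
{\bf Theorem \ref{MAIN}.} {\sl Let $M$ be a compact K\"ahler surface. Let $X$ be its universal covering, or any Galois covering of $M$ with non-amenable group. Then $X$ is an increasing union of relatively compact, locally Stein domains. If $X$ contains no compact curves, these domains are Stein.}

\medskip
The theorem covers all aspherical K\"ahler surfaces, and it allows fundamental groups with Kazhdan's property (T) and without infinite linear quotients. The K\"ahler assumption is necessary, as the Hopf surface shows. The second statement fails for the infinite cyclic coverings of a torus without curves.

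\medskip\noindent
{\bf Corollary \ref{ENV}.} {\sl Let $X$ be the universal covering of a compact K\"ahler surface with large fundamental group. Then every relatively compact domain in $X$ has a Stein envelope of holomorphy, spread over a relatively compact part of $X$. Moreover, $X$ is Stein if and only if $H^1(X,\mathcal O)$ is Hausdorff.}

\medskip
We do not prove that $X$ itself is Stein. An increasing union of Stein manifolds need not be Stein \cite{For76}, and our method does not give the Runge property of the exhaustion.

\smallskip
The proof runs as follows. The envelope of a ball is a union of compact sets $H$, obtained by filling Hartogs figures. These sets are pseudoconcave outside the ball, and their capacity is comparable to their size. In Section 3 we show that the equilibrium potential of $H$ is pluriharmonic off $H$, up to an $L^2$-error which does not depend on $H$. If the group is non-amenable and the sets $H$ are unbounded, the potentials yield a measure on positive pluriharmonic functions. Its entropy is a plurisubharmonic function with invariant Levi form (Section 4). This either bounds the sets $H$ or produces a holomorphically convex intermediate covering. The latter case is settled in Section 5.

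The integration by parts in Section 3 goes back to Grauert and Riemenschneider \cite{GrRi70}. It is the analogue of the Miranda--Talenti inequality on convex domains, and it is basic to the work of Gromov \cite{Gro89} and Napier--Ramachandran \cite{NaRa95} on ends of K\"ahler manifolds. The limit measure in Section 4 is modelled on Patterson's construction of conformal densities, and its entropy on Furstenberg's. For amenable groups we use the harmonic maps of Mok \cite{Mok95} and Korevaar--Schoen \cite{KoSc97}.

\section{Preliminaries}

Let $(M,\omega)$ be a connected compact K\"ahler surface and let $X\to M$ be a connected Galois covering with infinite group $\Gamma$. The pull-back of $\omega$ is again denoted by $\omega$. We fix $o\in X$ and write $dd^c=i\partial\bar\partial$. The unit disc is $\DD$, and a \emph{curve} is an analytic set of pure dimension one.

For $E\subset X$, denote by $|E|$ its volume and by $N_r(E)$ its closed $r$-neighbourhood. As $X$ has bounded geometry, $|N_r(E)|\le C(r)|N_1(E)|$. Moreover, there is a smooth function $d_E$ with $|d_E-d(\cdot,E)|\le 1$, whose gradient and Hessian are bounded independently of $E$. Composing $d_E/r$ with a cut-off, we obtain for $r\ge2$ functions $0\le\psi_{E,r}\le1$ with
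\begin{equation}\label{PSI}
\psi_{E,r}=1\ \hbox{on } N_1(E),\qquad \psi_{E,r}=0\ \hbox{off } N_{3r}(E),\qquad |\Delta\psi_{E,r}|\le C/r .
\end{equation}

A closed set $H\subset X$ is \emph{pseudoconcave outside} a compact set $K$ if $X\setminus H$ is locally Stein at every point of $X\setminus K$. If $K$ is empty, $H$ is called pseudoconcave. We use the following facts.

\begin{itemize}
\item[(P1)] In dimension two, $H$ is pseudoconcave outside $K$ if and only if no smooth, strictly plurisubharmonic function, defined near a point of $H\setminus K$, has a local maximum on $H$ at that point \cite{Slo86}. A pseudoconcave subset of a curve is a union of irreducible components.
\item[(P2)] Let $H\subset\DD^2$ be pseudoconcave and proper over the first factor. If its fibres are finite over a set of positive area, then $H$ is a curve (Oka--Nishino \cite{Nis62}).
\item[(P3)] If a compact set has no non-empty compact pseudoconcave subset, then it has a neighbourhood carrying a smooth, strictly plurisubharmonic function \cite{Shc21}.
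\end{itemize}

\begin{lem}\label{RHO}
Let $H$ be a closed set with compact boundary, pseudoconcave outside $K$. Near $\partial H$ there is a smooth function $\rho$ on $X\setminus H$ such that $\rho+\log d(\cdot,H)$ is bounded, and $dd^c\rho\ge -C\omega$ outside $N_{1/2}(K)$.
\end{lem}

\begin{proof}
Cover $\partial H$ by finitely many small coordinate balls. In each of them let $\rho_j$ be minus the logarithm of the Euclidean distance to $H$. The differences $\rho_j-\rho_k$ are bounded on smaller balls. By Oka's lemma, $\rho_j$ is plurisubharmonic if the ball does not meet $K$. Choose smooth functions $\zeta_j$ which vanish on still smaller balls covering $\partial H$ and are very negative near the edge of the $j$-th ball. Then $\max_j(\rho_j+\zeta_j)$ is continuous and has the required properties. We smooth it by Richberg's theorem.
\end{proof}

From now on $K$ is a closed ball centred at $o$, of radius at least $1$. Constants may depend on $X$ and $K$.

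\begin{defi}
Let $\Phi$ be a holomorphic embedding of a neighbourhood of $\overline\DD{}^2$ into $X$. If a compact set $H$ contains the image of $(\{0\}\times\overline\DD)\cup(\overline\DD\times\partial\DD)$, we call $H\cup\Phi(\overline\DD{}^2)$ an extension of $H$. A \emph{Hartogs set} over $K$ is a set obtained from $K$ by finitely many extensions. The union of the interiors of all Hartogs sets over $K$ is denoted by $P(K)$.
\end{defi}

The union of two Hartogs sets is a Hartogs set. Hence $P(K)$ satisfies the continuity principle for Hartogs figures, and it is locally Stein \cite{DoGr60}.

\begin{lem}\label{HARTOGS}
Let $H$ be a Hartogs set over $K$.
\begin{itemize}
\item[(i)] $H$ is connected and pseudoconcave outside $K$. Every function which is plurisubharmonic near $H$ attains its maximum over $H$ on $K$.
\item[(ii)] Let $\mathcal D\subset X\setminus K$ be a closed, embedded analytic disc. If $\partial\mathcal D$ does not meet $H$, then neither does $\mathcal D$.
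\item[(iii)] There is $c>0$, independent of $H$, such that for every $x\in H$ and every Lipschitz function $v$ equal to $1$ on $H$,
$$\textstyle\int_{N_2(x)}(v^2+|\nabla v|^2)\ge c .$$
\end{itemize}
\end{lem}

\begin{proof}
We prove (i) and (ii) by induction on the number of extensions. Every new point is an interior point of a disc $\Phi(\{t\}\times\overline\DD)$ whose boundary lies in the previous set. This gives (i), by the maximum principle and (P1).

In (ii), the disc $\mathcal D$ misses the previous set by induction. So its intersection number with $\Phi(\{t\}\times\overline\DD)$ is defined for all $t$, is constant, and vanishes for $t=0$. By the positivity of intersections, $\mathcal D$ misses all these discs.

(iii) The claim is clear if $d(x,K)\le1$. Otherwise take a coordinate ball of uniform size, centred at $x$ and contained in $N_1(x)$. By (ii), every circle centred at $x$ and lying in a complex line meets $H$. On such a circle, with radius bounded below, the integral of $v^2+|\nabla v|^2$ is bounded below. These circles fill a spherical shell, and we integrate over it.
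\end{proof}

The main theorem will follow from two properties of $X$:
\begin{itemize}
\item[(A)] for every $K$, the Hartogs sets over $K$ lie in a fixed compact set;
\item[(B)] every non-empty compact pseudoconcave subset of $X$ is a curve.
\end{itemize}
They hold in the presence of sufficiently positive potentials.

\begin{lem}\label{BIG}
Properties {\rm(A)} and {\rm(B)} hold in each of the following cases.
\begin{itemize}
\item[(a)] There is a closed semipositive $(1,1)$-form $\theta$ on $M$, with $\int_M\theta^2>0$, whose pull-back to $X$ is $dd^cU$ for a function $U$ bounded below.
\item[(b)] Some quotient $X'$ of $X$ by a subgroup of $\Gamma$ is holomorphically convex, with two-dimensional Remmert reduction.
\end{itemize}
\end{lem}

\begin{proof}
In case (a) put $X'=L=M$. A nef class of positive volume contains a K\"ahler current with analytic singularities (\cite{DePa04}, Thm.\,0.5 and Thm.\,3.2). In case (b) put $U=0$ and let $L$ be a large sublevel set of a plurisubharmonic exhaustion of $X'$. Then $L$ has a strongly pseudoconvex neighbourhood, whose exceptional curve supports an effective divisor with positive dual bundle \cite{Gra62}.

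Let $q\colon X\to X'$ be the projection. After rescaling $U$, in both cases we obtain a compact analytic set $Z$ of dimension at most one and a function $\varphi$ near $L$ with the following properties: $\varphi$ is smooth off $Z$, it tends to $-\infty$ along $Z$, and $dd^c(U+\varphi\circ q)\ge\omega$. For small $\varepsilon>0$, the function
$$\Psi=U+\varphi\circ q+\varepsilon d_o$$
is strictly plurisubharmonic near $q^{-1}(L)$. We may choose $L$ so that $q^{-1}(L)$ contains any given compact set. If it contains $K$, it contains all Hartogs sets over $K$, by Lemma \ref{HARTOGS}(i).

By (P1), a compact pseudoconcave set on which $\Psi\not\equiv-\infty$ cannot exist. So every such set lies in $q^{-1}(Z)$, and (B) follows.

On a Hartogs set $H$ we have $\Psi\le\max_K\Psi$, and so $\varphi\circ q\le C-\varepsilon\,d(\cdot,o)$. By compactness, there is a constant $C'$ such that every point of $L$ lies on a small analytic disc with $\varphi\ge-C'$ on its boundary. Lift such a disc through a point $x\in q^{-1}(L)$. If $x$ is far from $o$, the boundary of the lift misses $H$. Then $x\notin H$, by Lemma \ref{HARTOGS}(ii). This proves (A).
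\end{proof}

\section{The Levi form of an equilibrium potential}

In this section $Y$ is one of the following:
\begin{itemize}
\item[(I)] $Y=X$, and $\Gamma$ is non-amenable;
\item[(II)] $Y\subset X$ is a domain with smooth, non-empty, Levi-flat boundary, and a subgroup of $\Gamma$ acts cocompactly on $\overline Y$.
\end{itemize}
In both cases the Poincar\'e inequality
\begin{equation}\label{POINCARE}
\textstyle\int_Y v^2\le C\int_Y|\nabla v|^2,\qquad v\in H^1_0(Y),
\end{equation}
holds. In case (I) this is Brooks' theorem \cite{Bro85}. In case (II), solve the Dirichlet problem on the compact quotient. This gives a bounded function $e\ge0$ on $Y$ with $-\Delta e=1$, and (\ref{POINCARE}) follows from $-\Delta e\ge e/\sup e$.

Let $H\subset Y$ be compact, and either pseudoconcave or pseudoconcave outside $K$. Let $\rho$ be as in Lemma \ref{RHO}. For a large regular value $R$ of $\rho$, the set $H_R=H\cup\{\rho\ge R\}$ is compact, has smooth boundary, and lies in $N_{1/2}(H)$. Its \emph{equilibrium potential} $g=g_R$ minimizes the Dirichlet integral among the functions in $H^1_0(Y)$ equal to $1$ on $H_R$. It is Lipschitz and superharmonic on $Y$, harmonic off $H_R$, and $0\le g\le1$. The measure $-\Delta g$ has mass
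$$\textstyle\cc(R)=\int_Y|\nabla g|^2 .$$
The function $\cc$ is non-increasing. At regular values, Hadamard's variational formula gives
\begin{equation}\label{HADAMARD}
\textstyle\cc'(R)=-\int_{\{\rho=R\}}|\nabla g|^2/|\nabla\rho|\;d\sigma .
\end{equation}
As $\cc'$ is integrable, $|\cc'(R)|$ is arbitrarily small for suitable large $R$.

Put $\Theta=dg\wedge d^cg$ on $Y\setminus H_R$, and $\Theta=0$ on $H_R$.

\begin{prop}\label{LEVI}
Let $h$ be a smooth function on $\overline Y$ with bounded derivatives, such that $1\le h\le A$ and $dh\wedge d^ch\le -A\,dd^ch$. Let $0\le\chi\le1$ be smooth, equal to $1$ outside a compact set and to $0$ on $N_{1/2}(K)$. Then
$$\int_{Y\setminus H_R}\chi^2|dd^cg|^2+\int_Y\chi^2\,\Theta\wedge(-dd^ch)\le C_A\int_Y|\nabla\chi|^2|\nabla g|^2+C_{A,H}\,|\cc'(R)| .$$
The constant $C_A$ does not depend on $H$. If $H$ is pseudoconcave, one may take $\chi\equiv1$.
\end{prop}

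\begin{proof}
All integrals are over $\Omega=Y\setminus H_R$. There $g$ is smooth up to the boundary and lies in $H^2$, so Stokes' theorem applies. The form $\Theta$ restricts to zero on $\partial\Omega$, and $d\Theta=-dg\wedge dd^cg$. For $\phi=\chi^2h$ we get
\begin{equation}\label{STOKES}
\int\Theta\wedge dd^c\phi=\int d\phi\wedge d^cg\wedge dd^cg=\int_{\partial\Omega}\phi\,d^cg\wedge dd^cg-\int\phi\,(dd^cg)^2 .
\end{equation}
Since $g$ is harmonic, $dd^cg$ is primitive. So $-(dd^cg)^2$ is a fixed positive multiple of $|dd^cg|^2\omega^2$.

Near $\{\rho=R\}$ write $g-1=\lambda(\rho-R)$. On this hypersurface $|\lambda|=|\nabla g|/|\nabla\rho|$, and
$$d^cg\wedge dd^cg=\lambda^2\,d^c\rho\wedge dd^c\rho .$$
Where $\phi\ne0$, the right-hand side is at least $-C_H\lambda^2|\nabla\rho|\,d\sigma$, by Lemma \ref{RHO}. The same computation shows that $\partial Y$, being Levi-flat, contributes nothing. By (\ref{HADAMARD}), the boundary term in (\ref{STOKES}) is at least $-C_{A,H}|\cc'(R)|$.

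Now expand $dd^c\phi$, and integrate by parts the term containing $dd^c\chi^2$. The left-hand side of (\ref{STOKES}) becomes
$$\int\chi^2\,\Theta\wedge dd^ch+\int\Theta\wedge dh\wedge d^c\chi^2+\int h\,dg\wedge d^c\chi^2\wedge dd^cg .$$
Apply the Cauchy--Schwarz inequality to the last two integrals, using $dh\wedge d^ch\le-A\,dd^ch$ in the first of them. For every $\varepsilon>0$, their sum is at most
$$\varepsilon\int\chi^2\,\Theta\wedge(-dd^ch)+\varepsilon\int\chi^2|dd^cg|^2+C_{A,\varepsilon}\int|\nabla\chi|^2|\nabla g|^2 .$$
Taking $\varepsilon$ small gives the statement.
\end{proof}

We will use Caccioppoli's inequality for the bounded superharmonic function $g$:
\begin{equation}\label{CACC}
\textstyle\int_{N_2(x)}|\nabla g|^2\le C\int_{N_3(x)}g\le C',\qquad\hbox{if } N_3(x)\subset Y .
\end{equation}
In case (II), if $H_R$ stays at distance at least $1$ from $\partial Y$, the integral of $|\nabla g|^2$ is also uniformly bounded on the unit balls near $\partial Y$, since $g$ vanishes on $\partial Y$.

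\begin{lem}\label{CURVE}
Let $H\ne\emptyset$ be compact and pseudoconcave. If $H$ is not a curve, there are regular values $R_k\to\infty$ with $\cc'(R_k)/\cc(R_k)^2\to0$.
\end{lem}

\begin{proof}
Otherwise $(1/\cc)'\ge a>0$ for almost all large $R$. Then $\cc(R)\le C/R$, and $\|g_R\|^2_{H^1}\le C/R$ by (\ref{POINCARE}). Thus $H$ has zero capacity, and so its three-dimensional Hausdorff measure vanishes. In local coordinates at a point of $H$, almost every complex line through that point meets $H$ in a set of zero length \cite{Shi68}. Hence there is a coordinate bidisc about the point in which $H$ is proper over the first factor.

Suppose that the fibre of $H$ over $z$ has at least $m$ points. On the disc $\{z\}\times\DD$, the function $g_R$ equals $1$ on $m$ discs with distinct fixed centres and radius comparable to $e^{-R}$. Such a small disc has planar capacity comparable to $1/R$. Therefore
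$$\liminf_{R\to\infty}\ R\,\|g_R(z,\cdot)\|^2_{H^1(\DD)}\ge c\,m .$$
By Fatou's lemma, almost all fibres are finite. By (P2), $H$ is a curve.
\end{proof}

\section{Pluriharmonic functions on $X$}

In this section we show that a failure of (A) or (B) forces $X$ to carry many pluriharmonic functions.

\begin{defi}
A \emph{degeneracy form} on $X$ is a non-zero, smooth, $\Gamma$-invariant, semipositive form $\theta=dd^cU$, with $U$ bounded below, together with a non-constant pluriharmonic function $y$ on $X$ such that $\partial y$ vanishes on the kernel of $\theta$ at every point.
\end{defi}

\begin{prop}\label{ENTROPY}
Assume that $\Gamma$ is non-amenable and that {\rm(A)} or {\rm(B)} fails. Then $X$ has a degeneracy form with $y>0$.
\end{prop}

\begin{proof}
{\bf Step 1: almost pluriharmonic potentials.} We construct compact sets $E_k$ and positive multiples $g_k$ of their equilibrium potentials in $X$ such that, with $V_k=|N_1(E_k)|$,
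\begin{itemize}
\item[(1)] $\mu_k=-\Delta g_k$ has mass $V_k$;
\item[(2)] $\int_{N_r(E_k)}g_k\le C(r)V_k$ for every $r$;
\item[(3)] $\int_{X\setminus N_1(E_k)}|dd^cg_k|^2=o(V_k)$.
\end{itemize}
In both cases below we take $E_k=H_R$ and $g_k=(V_k/\cc(R))\,g_R$, so that (1) holds.

Suppose that (A) fails, and take Hartogs sets $H$ with diameters tending to infinity. They are connected, so $V_k\to\infty$. Sum Lemma \ref{HARTOGS}(iii) over a maximal $5$-separated subset of $H$ and use (\ref{POINCARE}). This gives $V_k\le C\,\cc(R)$, so the factor $V_k/\cc(R)$ is bounded and (2) follows. Apply Proposition \ref{LEVI} with $h=1$ and with a fixed $\chi$ equal to $1$ off $N_1(K)$. For each $H$ choose $R$ with $C_{1,H}|\cc'(R)|\le1$. By (\ref{CACC}), the integral in (3) is bounded, and (3) follows.

Suppose that (B) fails. Take a compact pseudoconcave set $H$ which is not a curve, and $R=R_k$ as in Lemma \ref{CURVE}. Now $V_k$ is bounded above and below. Property (2) holds because the Green potential of a fixed compact set, with respect to the volume measure, is bounded. Property (3) is Proposition \ref{LEVI} with $h=\chi=1$.

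\smallskip\noindent
{\bf Step 2: the distribution of $g_k$.} For $t>0$ we have
$$\textstyle\int|\nabla\min(g_k,t)|^2=\int\min(g_k,t)\,d\mu_k\le tV_k .$$
So (\ref{POINCARE}) gives
\begin{equation}\label{WEAK}
|\{g_k>t\}|\le CV_k/t .
\end{equation}
On the other hand, by (\ref{PSI}),
$$\textstyle V_k=\int\psi_{E_k,r}\,d\mu_k=-\int g_k\,\Delta\psi_{E_k,r}\le\frac Cr\int_{N_{3r}(E_k)}g_k .$$
Hence $\int(g_k-t)^+\ge\big(r/C-t\,C(r)\big)V_k$ for all $r\geq2$ and $t>0$. Consequently
\begin{equation}\label{LOG}
\textstyle V_k^{-1}\int(g_k-t)^+\to\infty\quad\hbox{as } t\to0,\ \hbox{uniformly in } k .
\end{equation}

Choose $t_k\to0$ so slowly that the integral in (3) is $o(t_kV_k)$. Fix a compact set $F\ni o$ whose translates cover $X$. By Harnack's inequality, $g_k\le C_0\,g_k(\gamma o)$ on $\gamma F$ whenever $\gamma o$ is far enough from $E_k$. Put $I_k=\int(g_k-C_0t_k)^+$. By (\ref{LOG}), $V_k=o(I_k)$. By (2), we can choose $r_k\to\infty$ so slowly that the integral of $g_k$ over $N_{3r_k}(E_k)$ is $o(I_k)$.

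For $\gamma\in\Gamma$ define
$$p_k(\gamma)=\begin{cases}(g_k(\gamma o)-t_k)^+,&\hbox{if } d(\gamma o,E_k)\ge r_k,\\ 0,&\hbox{otherwise,}\end{cases}\qquad Z_k=\sum_\gamma p_k(\gamma).$$
In the first case $\int_{\gamma F}(g_k-C_0t_k)^+\le C\,p_k(\gamma)$. The remaining translates of $F$ lie in $N_{3r_k}(E_k)$. It follows that $Z_k\ge c\,I_k$ for large $k$. Therefore
\begin{equation}\label{NEGLIGIBLE}
\textstyle V_k+\int_{N_{3r_k}(E_k)}g_k=o(Z_k).
\end{equation}
Moreover, by (\ref{WEAK}) and Harnack's inequality, for every fixed $b>0$,
\begin{equation}\label{COUNT}
\#\{\gamma:\ d(\gamma o,E_k)\ge r_k,\ g_k(\gamma o)>b\,t_k\}\le C(b)\,V_k/t_k .
\end{equation}

\smallskip\noindent
{\bf Step 3: the limit measure.} Let $\mathcal P$ be the compact space of positive harmonic functions $y$ on $X$ with $y(o)=1$. If $p_k(\gamma)>0$, then $y_{k,\gamma}(x)=g_k(\gamma x)/g_k(\gamma o)$ is positive and harmonic on the open ball of radius $r_k$ about $o$. Let $m_k$ be the probability measure which gives weight $p_k(\gamma)/Z_k$ to $y_{k,\gamma}$. By Harnack's inequality and a diagonal argument, a subsequence of $m_k$ converges, after restriction to every ball, to a probability measure $m$ on $\mathcal P$.

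For a fixed ball $B$, the Cauchy--Schwarz inequality and (\ref{COUNT}) give
$$\int\!\Big(\int_B|dd^cy|\Big)dm_k(y)\le\frac1{Z_k}\sum_{p_k(\gamma)>0}\int_{\gamma B}|dd^cg_k|\le\frac{C_B}{Z_k}\Big(\frac{V_k}{t_k}\Big)^{1/2}(t_kV_k)^{1/2}.$$
By (\ref{NEGLIGIBLE}), this tends to zero. So the support of $m$ consists of pluriharmonic functions.

Fix $\sigma\in\Gamma$. Write $y^\sigma(x)=y(\sigma x)/y(\sigma o)$, so that $y_{k,\gamma}^\sigma=y_{k,\gamma\sigma}$. We claim that
\begin{equation}\label{REITER}
\textstyle\sum_\gamma\big|\,p_k(\gamma)\,y_{k,\gamma}(\sigma o)-p_k(\gamma\sigma)\big|=o(Z_k).
\end{equation}
Suppose first that $\gamma o$ and $\gamma\sigma o$ are both at distance at least $r_k$ from $E_k$. The two terms are then
$$\big(g_k(\gamma\sigma o)-t_k\,y_{k,\gamma}(\sigma o)\big)^+\quad\hbox{and}\quad\big(g_k(\gamma\sigma o)-t_k\big)^+ .$$
They differ by at most $C_\sigma t_k$, and both vanish unless $g_k(\gamma o)>t_k/C_\sigma$. By (\ref{COUNT}), these $\gamma$ contribute $O(V_k)$. By Harnack's inequality, the other $\gamma$ contribute at most $C_\sigma\int_{N_{3r_k}(E_k)}g_k$. So (\ref{REITER}) follows from (\ref{NEGLIGIBLE}).

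Passing to the limit in (\ref{REITER}), for every continuous function $f$ on $\mathcal P$ we get
\begin{equation}\label{CONFORMAL}
\textstyle\int y(\sigma o)\,f(y^\sigma)\,dm(y)=\int f\,dm .
\end{equation}
If $m$ were the Dirac mass at the constant function, then (\ref{REITER}) would give $\sum_\gamma|p_k(\gamma)-p_k(\gamma\sigma)|=o(Z_k)$ for every $\sigma$. This is Reiter's condition for amenability. Hence the support of $m$ contains a non-constant function.

\smallskip\noindent
{\bf Step 4: the entropy.} Put
$$U(x)=\int y(x)\log y(x)\,dm(y),\qquad\theta=dd^cU=\int\frac{dy\wedge d^cy}{y}\,dm(y).$$
The function $U$ is smooth and $U\ge-1/e$. The form $\theta$ is semipositive and non-zero. Its integrand is homogeneous of degree one in $y$, so $\sigma^*\theta=\theta$ by (\ref{CONFORMAL}). Finally, $\partial y$ vanishes on the kernel of $\theta$ for every $y$ in the support of $m$.
\end{proof}

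\begin{remark}\label{AMENABLE}
{\rm Let $X$ be simply connected and $\Gamma$ infinite and amenable. Then $\Gamma$ does not have property (T). By \cite{Mok95} and \cite{KoSc97}, there are an isometric action of $\Gamma$ on a real Hilbert space and a non-constant equivariant harmonic map $b$ from $X$ to that space. As $M$ is K\"ahler, $b$ is pluriharmonic. So $\theta=dd^c\|b\|^2$, together with a non-constant coordinate $y$ of $b$, is a degeneracy form.}
\end{remark}

If a degeneracy form has $\int_M\theta^2>0$, then Lemma \ref{BIG}(a) applies. For the remaining case we need two known results.

\begin{itemize}
\item[(P4)] (Complex bases \cite{Ste58}.) Let $f$ be a non-constant holomorphic function on a connected complex manifold $W$. There is a surjective holomorphic map $u$ from $W$ to a Riemann surface $\Sigma$, with $du\wedge df=0$, with the following property. Every holomorphic map $v$ from $W$ to a Riemann surface with $dv\wedge df=0$ factors holomorphically through $u$.
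\item[(P5)] (\cite{KaRa98}, Thm.\,1.2.) A Galois covering of a compact K\"ahler surface is holomorphically convex if its group does not have two ends and is isomorphic to a Zariski dense subgroup of a connected reductive complex group.
\end{itemize}

\begin{lem}\label{RANKONE}
Let $(\theta,y)$ be a degeneracy form with $\theta^2=0$. Assume either that $y>0$, or that $X$ is simply connected and $\Gamma$ is amenable. Then some quotient $X'$ of $X$ by a subgroup of $\Gamma$ is non-compact and holomorphically convex.
\end{lem}

\begin{proof}
Let $\widetilde M$ be the universal covering of $M$, and put $\Pi=\pi_1(M)$ and $\Pi_X=\pi_1(X)$. On $\widetilde M$ write $y={\rm Re}\,f$, with $f$ holomorphic. On the open set where $\theta\ne0$, its kernel is an invariant line field annihilated by $df$. Hence $df\wedge d(f\circ\gamma)=0$ for all $\gamma\in\Pi$.

By the universal property in (P4), $\Pi$ acts on $\Sigma$ and $u$ is equivariant. The surface $\Sigma$ is non-compact, as $f$ descends to it. Lift $u$ to a map $\tilde u$ from $\widetilde M$ to the universal covering $\widetilde\Sigma$, which is $\C$ or the upper half-plane $\HH$. Then $\tilde u$ is equivariant under a homomorphism $\varrho\colon\Pi\to{\rm Aut}(\widetilde\Sigma)$. Its image $\Lambda$ is infinite, since otherwise $\tilde u$ would descend to a compact manifold.

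Suppose that $X=\widetilde M$ and $\Gamma$ is amenable. By the Tits alternative, $\Lambda$ is virtually solvable. So a finite covering $M_1$ of $M$ has $b_1>0$. Let $X'$ be the covering of $M_1$ with group $H_1(M_1,\mathbb Z)/{\rm torsion}$. The lift of the Albanese map is a proper map from $X'$ to a vector space, and $X'$ is as required.

Now suppose that $y>0$. Then $\widetilde\Sigma=\HH$. No finite index subgroup of $\Lambda$ fixes a point of $\HH$, by the maximum principle. Nor can such a subgroup fix a boundary point, say $\infty$. Indeed, $d^c\log{\rm Im}\,\tilde u$ would descend to a compact K\"ahler surface, on which the non-zero seminegative form $dd^c\log{\rm Im}\,\tilde u$ would be exact. Thus $\Lambda$ is non-elementary, and so it is either discrete or dense in $PSL(2,\R)$. The normal subgroup $\varrho(\Pi_X)$ of $\Lambda$ preserves the non-constant harmonic function induced by $y$ on $\HH$.

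If $\Lambda$ is discrete, then $X'=\widetilde M/(\Pi_X\cdot\ker\varrho)$ maps properly onto the open Riemann surface $\HH/\varrho(\Pi_X)$. If $\Lambda$ is dense, then the closure of $\varrho(\Pi_X)$ is a proper normal subgroup of $PSL(2,\R)$, hence trivial. In this case $X'=\widetilde M/\ker\varrho$ is a quotient of $X$. It is holomorphically convex by (P5).
\end{proof}

\section{Coverings fibred over a Riemann surface}

Lemma \ref{BIG}(b) deals with a covering $X'$ whose Remmert reduction is a surface. Here we treat the other possibility.

\begin{prop}\label{FIBRED}
Assume that a quotient $X'$ of $X$ by a subgroup of $\Gamma$ is holomorphically convex, with one-dimensional Remmert reduction. Then either $X$ maps properly onto an open Riemann surface, or {\rm(A)} and {\rm(B)} hold.
\end{prop}

\begin{proof}
Let $N\subset\Gamma$ be the image of the fundamental group of a generic fibre of the Remmert reduction. It is finitely generated. The image of that fundamental group in $\pi_1(X')$ is normal, and the quotient is the orbifold fundamental group of the base (cf.\,\cite{CKO03}). So $X/N$ maps properly, with connected fibres, onto an open Riemann surface $B$, which is an orbifold covering of the base. Let $s\colon X\to B$ be the induced map. Its regular fibres are connected $N$-coverings of compact curves. If $N$ is finite, then $s$ is proper. Assume that $N$ is infinite.

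\smallskip\noindent
{\bf Proof of (B).} Let $H$ be compact and pseudoconcave. Let $b$ be a boundary point of $s(H)$ at which a small coordinate disc touches $s(H)$ from outside. Such points are dense in the boundary. Near $b$ there is a smooth subharmonic function $u$ which has a strict maximum on $s(H)$ at $b$.

The set $H_b=H\cap s^{-1}(b)$ is pseudoconcave. Otherwise, by (P1), some strictly plurisubharmonic $v$ would have a strict local maximum on $H_b$. Then $v+j\,u\circ s$ would have a local maximum on $H$ for large $j$. So $s^{-1}(b)$ has a compact component, and $b$ is a critical value. The critical values form a discrete set. Hence $s(H)$ is finite and $H$ is a curve.

\smallskip\noindent
{\bf Proof of (A).} Let $\tau$ be a smooth, strictly subharmonic exhaustion of $B$. By Lemma \ref{HARTOGS}(i), all Hartogs sets $H$ over $K$ lie over one compact subset of $B$. Choose a smoothly bounded domain $D\Subset B$, with no critical values on its boundary, such that $Y=s^{-1}(D)$ contains $N_4(H)$ for all these $H$. Then $Y$ is of type (II), for the group $N$. Let $g=g_R$ be as in Section 3. All constants below are independent of $H$ and $R$.

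Fix a finite symmetric generating set of $N$, with word length $|\cdot|$ and growth function $\beta$. Fix a closed disc $D_1\subset D$ of regular values, and a compact set $Q\cong D_1\times\overline\DD$ on which $s$ is the first projection. For $\gamma\in N$, put
$$\textstyle a(\gamma)=\int_{\gamma Q}g .$$
Choose $r_0$ so that $N_{r_0}(N\cdot o)$ contains $\overline Y$. Let $\Sigma$ be the finite set of those $\gamma\in N$ with $d(\gamma o,H)\le r_0$. We prove three estimates for $a$.

\smallskip
(1) {\it There is $c_1>0$ such that $a\ge2c_1$ on $\Sigma$.} By Lemma \ref{HARTOGS}(iii) and (\ref{CACC}), we have $\int_{N_3(x)}g\ge c$ for all $x\in H$. Now apply the weak Harnack inequality to the non-negative superharmonic function $g$ on $Y$.

(2) {\it There is an integer $r_1\geq1$ such that $a\le c_1$ at word distance at least $r_1$ from $\Sigma$.} Let $e$ be the function introduced after (\ref{POINCARE}). By (\ref{PSI}), the function $\psi_{H,r}+Ce/r$ is non-negative and superharmonic on $Y$, and at least $1$ on $H_R$. So it dominates $g$. Thus $g\le C/r$ off $N_{3r}(H)$, and (2) follows because $N$ acts properly.

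(3) {\it For every large $\ell$, and a suitable $R=R(H,\ell)$,}
$$\sum_{|\gamma|\ge C\ell}\ \sum_{|\sigma|=1}|a(\gamma\sigma)-a(\gamma)|^2\le C\,\frac{\beta(C\ell)}{\ell^2}.$$
The fibres over $D_1$ are connected. By the Poincar\'e inequality along them, each term is at most $C\int_{\gamma Q'}\Theta\wedge s^*dd^c\tau$, where $Q'\subset Y$ is a fixed compact set.

Apply Proposition \ref{LEVI} with $h=A'-\tau\circ s$, for a large constant $A'$. For the intrinsic distance of $\overline Y$, take $\chi$ equal to $0$ on the ball of radius $\ell$ about $o$ and to $1$ outside the ball of radius $3\ell$, with $|\nabla\chi|\le C/\ell$. The space $\overline Y$ is quasi-isometric to $N$, and the local energies of $g$ are bounded. So the right-hand side of the proposition is at most $C\beta(C\ell)/\ell^2$, once $|\cc'(R)|$ is small enough. This gives (3).

\smallskip
Let $\Sigma'$ be the $r_1$-neighbourhood of $\Sigma$ in $N$, and let $\partial\Sigma'$ be the set of its points adjacent to its complement. By (1) and (2), within distance $r_1$ of each point of $\partial\Sigma'$ there is an edge along which $a$ changes by at least $c_1/r_1$. By (3),
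\begin{equation}\label{BOUNDARY}
\#\{\gamma\in\partial\Sigma':\ |\gamma|\ge C\ell\}\le C\,\beta(C\ell)/\ell^2\qquad\hbox{for all large }\ell .
\end{equation}

Suppose first that $\liminf\beta(\ell)/\ell^2=0$. For a suitable $\ell$, the right-hand side of (\ref{BOUNDARY}) is less than $1$. So $\partial\Sigma'$ lies in a fixed ball. As $\Sigma'$ is finite, it lies in the union of this ball and the finitely many finite components of its complement.

Otherwise $\beta(\ell)\ge c\,\ell^2$. By the isoperimetric inequality of Coulhon and Saloff-Coste \cite{CoSC93}, we then have $\#\partial\Sigma'\ge c\,(\#\Sigma')^{1/2}$. Taking one fixed $\ell$ in (\ref{BOUNDARY}) bounds $\#\partial\Sigma'$, and hence $\#\Sigma'$.

In both cases $\#\Sigma$ is bounded. The set $H$ is connected, contains $o$, and lies in $N_{r_0}(\Sigma\cdot o)$. So its diameter is bounded.
\end{proof}

\section{Stein domains in $X$}

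We can now put the preceding sections together.

\begin{theorem}\label{MAIN}
Let $M$ be a compact K\"ahler surface. Let $X$ be its universal covering, or any Galois covering of $M$ with non-amenable group. Then $X$ is an increasing union of relatively compact, locally Stein domains. If $X$ contains no compact curves, these domains are Stein.
\end{theorem}

\begin{proof}
If $X$ is compact, there is nothing to prove for the first statement. A compact simply connected K\"ahler surface without curves exists (a general K3 surface), and in the second statement, as in the rest of the paper, it is understood that $\Gamma$ is infinite.

Suppose that $X$ maps properly onto an open Riemann surface. Then it contains compact curves, and preimages of relatively compact domains give the exhaustion.

In all other cases we claim that (A) and (B) hold. Assume that one of them fails. By Proposition \ref{ENTROPY} or Remark \ref{AMENABLE}, there is a degeneracy form $\theta$. By Lemma \ref{BIG}(a) we have $\int_M\theta^2=0$, and so $\theta^2=0$. Then Lemma \ref{RANKONE} gives a non-compact, holomorphically convex quotient $X'$. Its Remmert reduction has dimension two or one. This contradicts Lemma \ref{BIG}(b) in the first case and Proposition \ref{FIBRED} in the second.

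By (A), the locally Stein set $P(K)$ is relatively compact. Let $P$ be its component containing $o$, which contains the open ball with closure $K$. Choosing each new ball so as to contain the closure of the previous domain, we obtain the exhaustion.

Finally, assume that $X$ contains no compact curves. By (B) and (P3), there is a smooth, strictly plurisubharmonic function $v$ near $\overline P$. Apply Lemma \ref{RHO} to $X\setminus P$, and extend $\rho$ smoothly to $P$. For large $C$, the function $\rho+Cv$ is a strictly plurisubharmonic exhaustion of $P$. By Grauert's theorem \cite{Gra58}, $P$ is Stein.
\end{proof}

\begin{remark}
{\rm Let $\Gamma$ be infinite, and suppose that $X$ does not map properly onto an open Riemann surface. The proof gives more, also when $X$ contains compact curves. Every compact subset of $X$ which contains no compact curve has a neighbourhood with a strictly plurisubharmonic function. Consequently, every relatively compact, locally Stein domain whose boundary contains no compact curve is a modification of a Stein space.}
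\end{remark}

In the next statement a large fundamental group is, as usual, infinite.

\begin{cor}\label{ENV}
Let $X$ be the universal covering of a compact K\"ahler surface with large fundamental group. Then every relatively compact domain in $X$ has a Stein envelope of holomorphy, spread over a relatively compact part of $X$. Moreover, $X$ is Stein if and only if $H^1(X,\mathcal O)$ is Hausdorff.
\end{cor}

\begin{proof}
The domain lies in a relatively compact Stein domain $P$. By \cite{Ros63}, it has a Stein envelope of holomorphy spread over $P$. An increasing union of Stein manifolds is Stein if and only if its first cohomology group with values in $\mathcal O$ is Hausdorff (\cite{Mar77}, \cite{Sil78}).
\end{proof}

The corollary applies to every aspherical compact K\"ahler surface, since a contractible K\"ahler manifold contains no compact curves. We end with the case of Hermitian symmetric spaces, which gives a discrete counterpart of the envelopes described in \cite{GeIa22}.

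\begin{cor}
Let $\mathcal B\subset\C^2$ be the ball or the bidisc, and let $\Gamma_0$ be a torsion-free cocompact lattice of automorphisms of $\mathcal B$. Let $\Lambda$ be a normal subgroup of $\Gamma_0$ with $\Gamma_0/\Lambda$ non-amenable. Then every $\Lambda$-invariant set which is compact modulo $\Lambda$ lies in a $\Lambda$-invariant Stein open set which is relatively compact modulo $\Lambda$. If $\Lambda\backslash\mathcal B$ contains no compact curves, it is an increasing union of Stein domains.
\end{cor}

\begin{proof}
Apply Theorem \ref{MAIN} to $X=\Lambda\backslash\mathcal B$. The preimage of a locally Stein domain in $X$ is locally Stein in $\mathcal B$, and hence Stein \cite{DoGr60}.
\end{proof}

\end{document}
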